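\documentclass{article}

\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{defn}{Definition}[section]
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{rem}[defn]{Remark}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lemma}[defn]{Lemma}

\newcommand{\longto}{\longrightarrow}
\newcommand{\integers}{\mathbb{Z}}
\newcommand{\rationals}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\Kth}{\mathrm{K}}
\newcommand{\Coh}{\mathrm{H}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\cd}{\mathrm{cd}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}
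\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Quot}{\mathrm{Quot}}

\begin{document}

\title{Twisted Quot-schemes and fields of\\strong $u$-invariant three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $k$ be a field of characteristic $\neq 2$, and let $u(k)$ be its $u$-invariant, i.\,e.\ the supremum of the dimensions of anisotropic quadratic forms over $k$. The \emph{strong $u$-invariant} $u_s(k)$ of \cite{hhk}, cf.\ also \cite{becher}, is the smallest number $n$ such that $u(k') \leq n$ for all finite extensions $k'/k$ and $u(F) \leq 2n$ for all function fields in one variable $F/k$. The factor $2$ expresses the expectation that $u$ doubles when a variable is adjoined. This is what happens over algebraically closed, finite and $p$-adic fields \cite{parimala-suresh, hhk, leep}, and $u_s$ is a power of $2$ in all these cases.

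Our main result provides fields for which the $u$-invariant triples. We construct a field $k$ of cohomological dimension one such that
\begin{displaymath}
  u(k') = 2, \qquad u(F) \leq 6 \qquad\text{and}\qquad u(k(t)) = 6
\end{displaymath}
for all $k'$ and $F$ as above. Thus $u_s(k) = 3$, a value that the ordinary $u$-invariant never takes. In particular, Kaplansky's conjecture \cite{kaplansky} that finite $u$-invariants are powers of $2$ fails for rational function fields, and it does so at the smallest possible value. Over the function fields $F/k$, the index of a Brauer class divides the square of its period, and this is sharp.

For general fields, Kaplansky's conjecture was disproved by A.~Merkurjev \cite{merkurjev}, who adjoins the function fields of all large quadrics. This cannot be done to $F = k(C)$, because the result would no longer be the function field of a curve; we may only enlarge the field of constants. In section \ref{virtual}, we single out a class of varieties whose function fields can be adjoined without harm: those on which the class of a geometric point is rational modulo $2$ in K-theory.

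The heart of the paper is theorem \ref{reduction}. It says that the index of any Brauer class of period $2$ over the function field of any curve can be brought down to $4$ by such a variety, regardless of the genus and of the ramification. The variety is a component of a Quot-scheme of twisted bundles, constructed in section \ref{quot}. The rational class on it comes from an identity for the Adams operation $\psi^2$, which we prove in section \ref{adams}. The field $k$ is then built in section \ref{towers}.

The closest earlier work is due to J.-L.~Colliot-Th\'el\`ene and D.~Madore \cite{ct-madore}. They found a field of cohomological dimension one over which a quartic del Pezzo surface has no rational point; this implies $u(k(t)) \geq 6$, but gives no upper bound. Our lower bound uses such a surface, and our tower of fields extends theirs. We have not found in the literature any field for which $u(k(t))$ was shown to be finite and larger than $2 \sup u(k')$; see \cite{bdm} for recent work on $u_s$. The idea of bounding indices over $k(C)$ by means of moduli of twisted bundles on $C$ is taken from M.~Lieblich \cite{lieblich}; it was applied to $u$-invariants in \cite{lps}. Euler characteristics are used to exclude zero-cycles of degree one in an argument of J.~Koll\'ar \cite[\S 5]{ct-madore} and in \cite{elw}.

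\section{Virtual points} \label{virtual}

All fields in this paper have characteristic $\neq 2$. A \emph{variety} over a field $k$ is a geometrically integral projective $k$-scheme, and a bar denotes base change to an algebraic closure $\bar{k}$.

For a projective $k$-scheme $X$, let $\Kth^0(X)$ be the Grothendieck ring of vector bundles, and let $\Kth_0(X)$ be the Grothendieck group of coherent sheaves. The latter is a module over the former and carries the Euler characteristic $\chi$. If $z$ is a smooth closed point of $\bar{X}$, then $\calO_z$ has a finite resolution by vector bundles and hence a class $[\calO_z] \in \Kth^0(\bar{X})$.

\begin{defn}
  A \emph{virtual point} of $X$ is a class $a \in \Kth^0(X)$ such that
  \begin{displaymath}
    \bar{a} - [\calO_z] \in 2\, \Kth^0(\bar{X}) + \Kth^0(\bar{X})_{\mathrm{tors}}
  \end{displaymath}
  for some smooth closed point $z \in \bar{X}$. We say that $a$ is \emph{located at} $z$.
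\end{defn}

This notion is stable under extensions of the base field, and every smooth rational point defines a virtual point. Suppose that $a$ is a virtual point of a variety $X$. Then for every field extension $K/k$, we have
\begin{equation} \label{rank}
  \chi(a \cdot \eta) \equiv \rk(\eta) \pmod 2 \qquad\text{for all } \eta \in \Kth_0(X_K).
\end{equation}
Indeed, both sides can be computed over $\bar{K}$. There $\chi([\calO_z] \cdot \eta) = \rk(\eta)$, because finitely generated modules over the regular local ring at $z$ have finite free resolutions.

\begin{lemma} \label{component}
  Let $Z$ be a projective scheme over a perfect field $k$, with a virtual point $a$ located at $z$. Let $X$ be the irreducible component of $Z$ that contains the image of $z$, with its reduced structure. Then $X$ is a variety, and $a|_X$ is a virtual point of $X$.
\end{lemma}
\begin{proof}
  The schemes $\bar{X}$ and $\bar{Z}$ coincide near $z$. A finite locally free resolution of $\calO_z$ on $\bar{Z}$ is locally split exact away from $z$, so it restricts to a resolution on $\bar{X}$. Hence $a|_X$ is a virtual point.

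  As $k$ is perfect, $\bar{X}$ is reduced. For an irreducible component $X'$ of $\bar{X}$, the integer $\chi(\bar{a} \cdot [\calO_{X'}])$ is odd if $X'$ is the unique component through $z$, and even otherwise. But $\Gal(\bar{k}/k)$ permutes the components transitively and fixes $\bar{a}$. So there is only one component.
\end{proof}

\begin{defn}
  A variety $S$ over $k$ is \emph{even} if $\chi(\xi) \equiv \rk(\xi) \pmod 2$ for all $\xi \in \Kth_0(S)$.
\end{defn}

An even variety of positive dimension has no rational point, since the structure sheaf of such a point would have rank $0$ and Euler characteristic $1$.

\begin{prop} \label{even}
  Let $S$ be an even variety over $k$. Then $S_K$ is even in each of the following cases:
  \begin{itemize}
   \item[i)] $K/k$ is finite of odd degree.
   \item[ii)] $K = k(X)$ for a variety $X$ with a virtual point.
   \item[iii)] $K = k(X)$ for a smooth conic $X$, and $\Br(k) \to \Br(k(S))$ is injective.
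   \item[iv)] $K$ is a directed union of extensions $K_i/k$ such that all $S_{K_i}$ are even.
  \end{itemize}
\end{prop}
\begin{proof}
  i) The direct image along $S_K \to S$ multiplies both $\chi$ and $\rk$ by $[K:k]$.

  ii) Let $a$ be the virtual point. Any $\xi \in \Kth_0(S_K)$ is the restriction of a class $\Xi \in \Kth_0(S \times X)$. We put
  \begin{displaymath}
    \xi' := \pr_{S*}(\pr_X^* a \cdot \Xi) \in \Kth_0(S).
  \end{displaymath}
  The projection formula, the congruence (\ref{rank}) over $k$ and flat base change give
  \begin{displaymath}
    \chi(\xi') = \chi(a \cdot \pr_{X*} \Xi) \equiv \rk(\pr_{X*} \Xi) = \chi(\xi) \pmod 2.
  \end{displaymath}
  Flat base change and the congruence (\ref{rank}) over $k(S)$ give
  \begin{displaymath}
    \rk(\xi') = \chi\big(a \cdot \Xi|_{X_{k(S)}}\big) \equiv \rk(\Xi) = \rk(\xi) \pmod 2.
  \end{displaymath}
  Since $S$ is even, the two left hand sides are congruent.

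  iii) If $X$ has a rational point, then ii applies. Otherwise, the quaternion algebra of $X$ is split neither over $k$ nor over $k(S)$. So all divisors on $X$ have even degree over these two fields. The Riemann-Roch formula $\chi = \rk + \deg$ shows that (\ref{rank}) holds over both of them with $a = 1$, and nothing else was used in the proof of ii.

  iv) Every coherent sheaf on $S_K$ is defined over some $K_i$.
\end{proof}

\section{Twisted bundles and Adams operations} \label{adams}

In this section and the next one, $k$ is perfect. Let $C$ be a smooth projective connected curve over $k$, not necessarily geometrically connected, with function field $F$. We fix a sum of quaternion classes
\begin{displaymath}
  \alpha = (f_1, g_1) + \ldots + (f_m, g_m) \in \Br(F), \qquad m \geq 1.
\end{displaymath}
No assumption is made about its ramification. We will describe the $\alpha$-twisted bundles as equivariant bundles on a covering of $C$.

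Put $W := (k^2)^{\otimes m}$, and let $\sigma_i, \tau_i \in \GL(W)$ act on the $i$th factor by the matrices
$\left(\begin{smallmatrix} 1 & 0\\ 0 & -1 \end{smallmatrix}\right)$ and $\left(\begin{smallmatrix} 0 & 1\\ 1 & 0 \end{smallmatrix}\right)$.
They generate a finite $2$-group $H$ that contains $\varepsilon := -\mathrm{id}_W$. The quotient $\Gamma := H/\langle \varepsilon \rangle \cong (\integers/2)^{2m}$ acts on
\begin{displaymath}
  L := F[x_1, y_1, \ldots, x_m, y_m] \big/ (x_i^2 - f_i,\; y_i^2 - g_i)_{i = 1, \ldots, m}
\end{displaymath}
if we let $\sigma_i$ change only the sign of $y_i$, and $\tau_i$ only the sign of $x_i$. This makes $L$ a Galois algebra over $F$ with group $\Gamma$. By Galois descent,
\begin{displaymath}
  A := (L \otimes_k \End(W))^{\Gamma}
\end{displaymath}
is a central simple $F$-algebra of degree $2^m$. The elements $x_i \otimes \sigma_i$ and $y_i \otimes \tau_i$ generate pairwise commuting subalgebras $(f_i, g_i)$ of $A$, so $A$ represents $\alpha$.

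Let $q: Y \to C$ be the normalization of $C$ in $L$. The curve $Y$ is smooth and projective, though possibly disconnected, and $H$ acts on it through $\Gamma$. We call an $H$-equivariant sheaf on $Y$, or on a product $Y \times Z$, \emph{twisted} if $\varepsilon$ acts on it as $-1$, and \emph{untwisted} if $\varepsilon$ acts as $1$. For example, $\calO_Y \otimes_k W$ is twisted.

\begin{lemma} \label{index}
  \begin{itemize}
   \item[i)] Let $K/k$ be a field extension such that $C_K$ is connected. If $Y_K$ carries a twisted vector bundle of constant rank $r$, then the index of $\alpha$ over the function field $K(C)$ divides $r$.
   \item[ii)] There is a twisted line bundle $\calL$ on $\bar{Y}$.
  \end{itemize}
\end{lemma}
\begin{proof}
  i) The generic fiber $M$ of this bundle is a free module of rank $r$ over $L' := L \otimes_F K(C)$. By Galois descent, $\Hom_{L'}(M, L' \otimes_k W)^{\Gamma}$ is a module over $A \otimes_F K(C)$ of dimension $2^m r$ over $K(C)$. The simple module over this algebra has dimension $2^m \cdot \ind(\alpha_{K(C)})$.

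  ii) By Tsen's theorem, $A$ splits over the function field of each component of $\bar{C}$. So $A \otimes_k \bar{k}$ contains an idempotent of reduced rank one. Its image is an $H$-stable submodule of rank one in the generic fiber of $\calO_{\bar{Y}} \otimes_k W$; let $\calL$ be the corresponding subbundle.
\end{proof}

The stabilizer in $\Gamma$ of a closed point of $\bar{Y}$ acts faithfully on the tangent line, because the action is generically free and $|\Gamma|$ is invertible in $k$. Hence it has order $1$ or $2$. Let $c_1, \ldots, c_s \in \bar{C}$ be the branch points of $q$. Then
\begin{displaymath}
  q^* c_j = 2 R_j
\end{displaymath}
for a reduced divisor $R_j$ on $\bar{Y}$, which is a single $\Gamma$-orbit. We put $R := \sum_j R_j$. The line bundle of a $\Gamma$-invariant divisor is always given its natural untwisted structure as a sheaf of rational functions.

The stabilizer in $H$ of a point $y \in R$ has order $4$; it is generated by $\varepsilon$ and some $\gamma$ with $\gamma^2 \in \{1, \varepsilon\}$. Let $R' \leq R$ be the reduced divisor of those points for which it is cyclic. This divisor is invariant under $\Gamma$ and under $\Gal(\bar{k}/k)$, so
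\begin{displaymath}
  N := \calO_Y(R')
\end{displaymath}
is an untwisted line bundle \emph{defined over $k$}. On the fiber of $\calL^{\otimes 2}$ at $y$, the element $\gamma$ acts as $-1$ if $\gamma^2 = \varepsilon$, and as $1$ if $\gamma^2 = 1$. The same holds for the fiber of $\bar{N}$. Thus all stabilizers act trivially on the fibers of $\calL^{\otimes 2} \otimes \bar{N}$, and consequently
\begin{equation} \label{square}
  \calL^{\otimes 2} \otimes \bar{N} \cong q^* M
\end{equation}
for a line bundle $M$ on $\bar{C}$. The canonical bundle $\omega$ of $\bar{C}$ has a square root, so we can choose a line bundle $U$ on $\bar{C}$ with $U^{\otimes 2} \cong M^{\otimes 2} \otimes \omega$. Comparing ranks and determinants, we get
\begin{equation} \label{theta}
  1 + [U]^2 = [M] \cdot (1 + [\omega]) \qquad\text{in } \Kth^0(\bar{C}).
\end{equation}
We will work with the twisted vector bundle of rank two
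\begin{displaymath}
  P := \calL^{-1} \otimes \big( \calO_{\bar{Y}}(R) \oplus q^* U \big)
\end{displaymath}
on $\bar{Y}$. In general, it is not defined over $k$.

Now let $Z$ be any projective $k$-scheme, with trivial $H$-action. We consider
\begin{displaymath}
  Y \times Z \stackrel{q}{\longto} C \times Z \stackrel{\pi}{\longto} Z
\end{displaymath}
and omit pullbacks from the factors in our notation. Let $\Kth^0_H(Y \times Z)$ be the Grothendieck ring of equivariant vector bundles. Since $q$ is finite and flat, $G \mapsto (q_* G)^H$ is an exact functor to vector bundles on $C \times Z$. Since $\pi$ is smooth and projective, we obtain a homomorphism
\begin{displaymath}
  I: \Kth^0_H(Y \times Z) \longto \Kth^0(Z), \qquad [G] \mapsto \pi_* [(q_* G)^H],
\end{displaymath}
which commutes with base change to $\bar{k}$. On all these Grothendieck rings, the Adams operation $\psi^2[G] = [\mathrm{Sym}^2 G] - [\Lambda^2 G]$ is a ring endomorphism.

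We abbreviate $\rho_j := [\calO_{\bar{Y}}(R_j)] - 1$ and $\delta_j := [\calO_{\bar{C}}(c_j)] - 1$.

\begin{lemma} \label{decomposition}
  For every untwisted vector bundle $G$ on $\bar{Y} \times \bar{Z}$, there are vector bundles $B_0$ on $\bar{C} \times \bar{Z}$ and $B_1, \ldots, B_s$ on $\bar{Z}$ such that
  \begin{displaymath}
    [G] = q^*[B_0] + \sum_{j = 1}^s \rho_j \cdot [B_j] \qquad\text{in } \Kth^0_H(\bar{Y} \times \bar{Z}).
  \end{displaymath}
\end{lemma}
\begin{proof}
  Put $B_0 := (q_* G)^H$. The natural map $q^* B_0 \to G$ is an isomorphism away from $R \times \bar{Z}$, where $q$ is a $\Gamma$-torsor. Let $y \in R_j$ have stabilizer $\langle \gamma \rangle \subset \Gamma$, and choose a local parameter $v$ at $y$ with $\gamma v = -v$. \'Etale locally at $c_j$, the covering $q$ is induced from the double covering $v \mapsto v^2$. If $G = G^+ \oplus G^-$ is the decomposition into eigenspaces of $\gamma$ there, then our map is the inclusion of $G^+ \oplus v G^+$. So it is injective, and its cokernel along $R_j \times \bar{Z}$ is the $(-1)$-eigenbundle of $\gamma$ in $G|_{R_j \times \bar{Z}}$.

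  As $\gamma$ also acts by $-1$ on $\calO(R_j)|_{R_j}$, and $R_j \cong \Gamma/\langle \gamma \rangle$, this eigenbundle has the form $\calO(R_j)|_{R_j} \otimes B_j$ for a vector bundle $B_j$ on $\bar{Z}$. Thus the two injections
  \begin{displaymath}
    q^* B_0 \longto G \qquad\text{and}\qquad \bigoplus_j B_j \longto \bigoplus_j \calO(R_j) \otimes B_j
  \end{displaymath}
  have the same cokernel. The fiber product of their targets over this cokernel is an extension of $G$ by $\bigoplus_j B_j$, and also an extension of $\bigoplus_j \calO(R_j) \otimes B_j$ by $q^* B_0$. This gives the formula.
\end{proof}

We will need the Adams-Riemann-Roch theorem \cite[Chapter V, \S 7]{fulton-lang} for $\pi$. It states that
\begin{equation} \label{arr}
  \psi^2(\pi_* x) = \pi_* \big( (1 + [\omega])^{-1} \cdot \psi^2 x \big) \qquad\text{in } \Kth^0(\bar{Z}) \otimes \rationals
\end{equation}
for all $x \in \Kth^0(\bar{C} \times \bar{Z})$; no regularity of $Z$ is required.

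\begin{prop} \label{identity}
  Let $x \in \Kth^0_H(\bar{Y} \times \bar{Z})$ be a difference of classes of twisted vector bundles. Then
  \begin{displaymath}
    \psi^2 \big( I(x \cdot [P]) \big) = I\big( \psi^2 x \cdot [\bar{N}] \big) \qquad\text{in } \Kth^0(\bar{Z}) \otimes \rationals.
  \end{displaymath}
\end{prop}
\begin{proof}
  Both sides are additive in $x$, so we may assume that $x$ is the class of a twisted vector bundle. Using lemma \ref{decomposition}, we write
  \begin{displaymath}
    x = [\calL] \cdot \Big( q^* b_0 + \sum_j \rho_j b_j \Big) \qquad\text{with } b_0 \in \Kth^0(\bar{C} \times \bar{Z}) \text{ and } b_j \in \Kth^0(\bar{Z}).
  \end{displaymath}
  For $i \neq j$, the Koszul complex of the disjoint divisors $R_i$ and $R_j$ is exact; hence $\rho_i \rho_j = 0$ and $[\calO(R)] = 1 + \sum_j \rho_j$. From $(1 + \rho_j)^2 = 1 + q^* \delta_j$, we get
  \begin{displaymath}
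    \rho_j^2 = q^* \delta_j - 2 \rho_j \qquad\text{and}\qquad \psi^2 \rho_j = q^* \delta_j.
  \end{displaymath}
  An invariant function with at most simple poles along $R_j$ is regular there, so $(q_* \calO(R_j))^H = \calO_{\bar{C}}$. By the projection formula, this implies
  \begin{displaymath}
    I(\rho_j \cdot q^* w) = 0, \quad\text{whereas}\quad I(q^* w) = \pi_* w, \qquad\text{for all } w \in \Kth^0(\bar{C} \times \bar{Z}).
  \end{displaymath}

  We first compute the left hand side. Expanding the product
  \begin{displaymath}
    x \cdot [P] = \Big( q^* b_0 + \sum_j \rho_j b_j \Big) \cdot \Big( q^*(1 + [U]) + \sum_j \rho_j \Big)
  \end{displaymath}
  with these rules, and using $\chi(\delta_j) = 1$, we find
  \begin{displaymath}
    I(x \cdot [P]) = \pi_* \big( b_0 (1 + [U]) \big) + \sum_j \pi_*(\delta_j b_j) = \pi_* \big( b_0 (1 + [U]) \big) + \sum_j b_j.
  \end{displaymath}
  According to (\ref{arr}) and (\ref{theta}), the image of this class under $\psi^2$ is
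  \begin{equation} \label{both}
    \pi_* \big( [M] \cdot \psi^2 b_0 \big) + \sum_j \psi^2 b_j.
  \end{equation}

  For the right hand side, equation (\ref{square}) yields
  \begin{displaymath}
    \psi^2 x \cdot [\bar{N}] = q^* \Big( [M] \cdot \psi^2 b_0 + \sum_j [M] \delta_j \cdot \psi^2 b_j \Big).
  \end{displaymath}
  Since $\chi([M] \delta_j) = 1$, the image of this class under $I$ is again (\ref{both}).
\end{proof}

\begin{rem} \upshape
  The point of this identity is that $P$ has disappeared from the right hand side, which is defined over $k$ whenever $x$ is. The bundle $P$ imitates the direct image of a line bundle under the Frobenius morphism in characteristic $2$; cf.\ \cite{pink-roessler} for the relation between the latter and (\ref{arr}).
\end{rem}

\section{Construction of the index reducing varieties} \label{quot}

We keep the notation of section \ref{adams}. Let $T$ be the pullback to $Y$ of a sufficiently ample line bundle on $C$. Then
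\begin{equation} \label{vanishing}
  \Coh^1(\bar{Y}, P \otimes \bar{T}) = 0,
\end{equation}
and the vector bundle $(q_*(P \otimes \bar{T} \otimes_k W))^H$ on $\bar{C}$ is generated by its global sections. We put
\begin{displaymath}
  E_0 := (P \otimes \bar{T})^{\vee} \qquad\text{and}\qquad E := E_0 \oplus E_0.
\end{displaymath}
As $q$ is generically a torsor, the equivariant homomorphisms from $E_0$ to $\calO_{\bar{Y}} \otimes_k W$ generate the sheaf of all homomorphisms generically. Hence there is an equivariant injection
\begin{displaymath}
  E \hookrightarrow \bar{V}, \qquad V := \calO_Y \otimes_k W^{\oplus e},
\end{displaymath}
for some $e$. Here $V$ is defined over $k$, while the twisted bundle $E$ of rank $4$ is only given over $\bar{k}$.

Let $\Quot$ be the Quot-scheme of all quotients of $V$ with the same Hilbert polynomial as $\bar{V}/E$. The group $H$ acts on it, and we denote by
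\begin{displaymath}
  Z \subseteq \Quot
\end{displaymath}
the fixed point scheme. It is projective over $k$ and parameterizes the equivariant quotients. Let
\begin{displaymath}
  0 \longto \calE \longto V \longto \calQ \longto 0
\end{displaymath}
be the universal sequence on $Y \times Z$. The twisted sheaf $\calE$ is flat over $Z$ with locally free fibers, so it is a vector bundle. We write $[\calQ] := [V] - [\calE]$. Let $z \in \bar{Z}$ be the point given by $E \subseteq \bar{V}$.

The following description of a point by a Koszul complex is a variant of the description of the diagonal in \cite{ellingsrud-stromme}.

\begin{prop} \label{koszul}
  \begin{itemize}
   \item[i)] The sheaf $\calF := \big( \pr_{\bar{Z}*} (E_0^{\vee} \otimes \bar{\calQ}) \big)^H$ is a vector bundle on $\bar{Z}$, and $[\calF] = I([\bar{\calQ}] \cdot [\bar{T}] \cdot [P])$.
   \item[ii)] The scheme $\bar{Z}$ is smooth at $z$.
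   \item[iii)] In $\Kth^0(\bar{Z})$, we have $[\calO_z] = \big( \sum_i (-1)^i [\Lambda^i \calF^{\vee}] \big)^2$.
  \end{itemize}
\end{prop}
\begin{proof}
  i) Since $\Coh^1$ is right exact on a curve, (\ref{vanishing}) implies $\Coh^1(E_0^{\vee} \otimes Q) = 0$ for \emph{every} quotient $Q$ of $\bar{V}$. Hence the direct image of $E_0^{\vee} \otimes \bar{\calQ}$ is a vector bundle whose formation commutes with base change, and its higher direct images vanish. These properties pass to the direct summand of invariants.

  ii) By the same vanishing, $\Ext^1(E, \bar{V}/E) = 0$. So the Quot-scheme is smooth at $z$, with tangent space $\Hom(E, \bar{V}/E)$. As $|H|$ is invertible in $k$, the fixed point scheme is smooth at $z$ as well. Its tangent space $\Hom(E, \bar{V}/E)^H$ is the fiber of $\calF \oplus \calF$ at $z$.

  iii) The composition $E \to \bar{V} \to \bar{\calQ}$ defines a section of $\calF \oplus \calF$. Its pullback to a $\bar{Z}$-scheme $B$ vanishes if and only if $\bar{V}_B \to \bar{\calQ}_B$ factors through $(\bar{V}/E)_B$. A surjection between flat families with the same Hilbert polynomial is an isomorphism; therefore the zero scheme of this section is the reduced point $z$. We have just seen that the rank of $\calF \oplus \calF$ at $z$ equals the dimension of the smooth scheme $\bar{Z}$ there. So the section is regular, and its Koszul complex $\Lambda^{\bullet}(\calF^{\vee} \oplus \calF^{\vee})$ resolves $\calO_z$.
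\end{proof}

\begin{prop} \label{rational}
  The scheme $Z$ has a virtual point located at $z$.
\end{prop}
\begin{proof}
  Let $r$ be an upper bound for the rank of $\calF$ on the components of $\bar{Z}$. In the $\lambda$-ring $\Kth^0(Z)$, we define
  \begin{displaymath}
    b := I\big( \psi^2([\calQ] \cdot [T]) \cdot [N] \big) \qquad\text{and}\qquad a := \sum_{i = 0}^r (-1)^i \lambda^i(b^{\vee}).
  \end{displaymath}
  All ingredients of these formulas are defined over $k$. By propositions \ref{identity} and \ref{koszul}.i, the class $\bar{b} - \psi^2 [\calF]$ is torsion. Newton's formulas express $i! \lambda^i$ as an integral polynomial in the additive operations $\psi^1, \ldots, \psi^i$, so $\lambda^i$ respects congruence modulo torsion. Furthermore, $\psi^2$ commutes with $\lambda^i$ and with duals. Modulo torsion, we thus have
  \begin{displaymath}
    \bar{a} \equiv \sum_{i = 0}^r (-1)^i \lambda^i \big( \psi^2 [\calF^{\vee}] \big) = \psi^2 w, \qquad w := \sum_{i = 0}^r (-1)^i [\Lambda^i \calF^{\vee}].
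  \end{displaymath}
  But $\psi^2 w = w^2 - 2 \lambda^2 w$, and $w^2 = [\calO_z]$ by proposition \ref{koszul}.iii.
\end{proof}

\begin{thm} \label{reduction}
  Let $C$ be a smooth projective connected curve over a perfect field $k$, and let $\alpha \in \Br(k(C))$ be a sum of quaternion classes. Then there is a variety $X = X(C, \alpha)$ over $k$ such that:
  \begin{itemize}
   \item[i)] $X$ has a virtual point.
   \item[ii)] If $K/k$ is a field extension such that $X(K) \neq \emptyset$ and $C_K$ is connected, then the index of $\alpha$ over $K(C)$ divides $4$.
  \end{itemize}
\end{thm}
\begin{proof}
  Let $X$ be the reduced irreducible component of $Z$ through the image of $z$. It is a variety with a virtual point, due to proposition \ref{rational} and lemma \ref{component}.

  The vector bundle $\bar{\calE}$ has rank $4$ at all points of $\bar{Y} \times \{z\}$. As $\bar{X}$ is connected, it has rank $4$ on all of $\bar{Y} \times \bar{X}$. Hence every point in $X(K)$ provides a twisted vector bundle of rank $4$ on $Y_K$, and lemma \ref{index}.i applies.
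\end{proof}

\section{Towers of fields and $u$-invariants} \label{towers}

Let $\Omega$ be an algebraically closed field, and choose distinct elements $\mu_0, \ldots, \mu_4 \in \Omega$. Over the rational function field $k_0 := \Omega(a_0, \ldots, a_4)$, we consider the quartic del Pezzo surface
\begin{displaymath}
  S: \quad \sum_{i = 0}^4 a_i x_i^2 = \sum_{i = 0}^4 \mu_i a_i x_i^2 = 0 \qquad\text{in } \PP^4.
\end{displaymath}
The generic member of this pencil of quadrics is given by the form
\begin{displaymath}
  \varphi := \langle a_0 (t - \mu_0), \ldots, a_4 (t - \mu_4) \rangle
\end{displaymath}
over $k_0(t)$. The theorem of Amer and Brumer \cite{amer, brumer} says that, for any extension $K/k_0$, the form $\varphi$ is isotropic over $K(t)$ if and only if $S(K) \neq \emptyset$.

We put $d_i := \prod_{j \neq i} a_j$. The next lemma is essentially contained in \cite[\S 4]{ct-madore}, where a similar surface is used.

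\begin{lemma} \label{delpezzo}
  \begin{itemize}
   \item[i)] Let $K/k_0$ be an extension in which no $d_i$ is a square. Then $\Pic(S_K)$ is generated by the hyperplane class $h$, and $\Br(K) \to \Br(K(S))$ is injective.
   \item[ii)] The surface $S$ is even over $k_0$.
  \end{itemize}
\end{lemma}
\begin{proof}
  i) The member $t = \mu_i$ of the pencil is a cone over a smooth quadric surface of discriminant $d_i$. Projection from its vertex makes $S$ a double covering of that surface. The two rulings pull back to classes $e_i, e_i' \in \Pic(\bar{S})$ with $e_i^2 = 0$ and $e_i \cdot e_i' = 2$. So $e_i - e_i' \neq 0$, and the Galois group acts on this class through the quadratic character of $d_i$. Over $k_0$, these five characters are distinct and nontrivial. Therefore $h$ and the $e_i - e_i'$ are linearly independent; they form a basis of $\Pic(\bar{S}) \otimes \rationals$ because $\Pic(\bar{S}) \cong \integers^6$.

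  Over $K$, the five characters are still nontrivial. So every Galois invariant class is a rational multiple of $h$, and even an integral one since $\bar{S}$ contains lines. Both assertions now follow from the exact sequence
  \begin{displaymath}
    0 \longto \Pic(S_K) \longto \Pic(S_{K^{\mathrm{sep}}})^{\Gal(K^{\mathrm{sep}}/K)} \longto \Br(K) \longto \Br(K(S)).
  \end{displaymath}

  ii) The coefficients of $\varphi$ are independent variables that generate $k_0(t)$ over $\Omega(t)$; hence $\varphi$ is anisotropic. By Springer's theorem, it stays anisotropic over extensions of odd degree. So all closed points of $S$ have even degree. Given $\xi \in \Kth_0(S)$, we have $c_1(\xi) = n h$ with $n \in \integers$ by i. Since $h$ is the anticanonical class and $h^2 = 4$, Riemann-Roch gives
  \begin{displaymath}
    \chi(\xi) = \rk(\xi) + 2n(n + 1) - \deg c_2(\xi) \equiv \rk(\xi) \pmod 2. \qedhere
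  \end{displaymath}
\end{proof}

\begin{prop} \label{tower}
  There is a field $k \supseteq k_0$ such that:
  \begin{itemize}
   \item[i)] Every finite extension of $k$ has degree a power of $2$.
   \item[ii)] Every quaternion algebra over $k$ is split.
   \item[iii)] Over every function field in one variable $F/k$, every sum of quaternion classes has index dividing $4$.
   \item[iv)] $S(k) = \emptyset$.
  \end{itemize}
\end{prop}
\begin{proof}
  Let $\calK$ be the class of all extensions $K/k_0$ such that $S_K$ is even and no $d_i$ is a square in $K$. By lemma \ref{delpezzo} and proposition \ref{even}, this class contains $k_0$ and is closed under
  \begin{itemize}
   \item[1.] finite extensions of odd degree,
   \item[2.] passing to the function field of a smooth conic, or of a variety with a virtual point,
   \item[3.] directed unions.
  \end{itemize}
  Note that none of these operations turns a nonsquare into a square.

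  We define a chain $k_0 \subseteq k_0' \subseteq k_1 \subseteq k_1' \subseteq \ldots$ in $\calK$. Given $k_n$, let $k_n'$ be the fixed field in $\bar{k}_n$ of a Sylow $2$-subgroup of the absolute Galois group. It is a directed union of finite extensions of odd degree, so it lies in $\calK$. It is perfect, and it satisfies i.

  Next we choose a set of varieties over $k_n'$ that consists of one smooth conic from each isomorphism class, and of one variety $X(C, \alpha)$ for each isomorphism class of pairs $(C, \alpha)$ as in theorem \ref{reduction}. We well-order this set and adjoin the function fields of its members one after the other, taking unions at limit ordinals. Since virtual points persist under base change, the resulting field $k_{n+1}$ lies in $\calK$. Each of the chosen varieties has a point over $k_{n+1}$.

  Let $k$ be the union of this chain. Then $k \in \calK$, which implies iv. Every irreducible polynomial and every conic over $k$ is defined over some $k_n'$; this gives i and ii. In particular, $k$ is perfect.

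  Finally, let $F$ and a sum of quaternion classes $\alpha \in \Br(F)$ be given. Then $F$ is the function field of a smooth projective connected curve over $k$. This curve and $\alpha$ are obtained by base change from a pair $(C, \alpha_n)$ over some $k_n'$. As $X(C, \alpha_n)$ has a point over $k$, theorem \ref{reduction}.ii proves iii.
\end{proof}

To pass from algebras to quadratic forms, we use the following classical facts about a field $F$; here $I^n F$ denotes the $n$th power of the fundamental ideal in the Witt ring. The Clifford invariant is an isomorphism from $I^2 F/I^3 F$ onto the $2$-torsion of $\Br(F)$, so the latter is generated by quaternion classes \cite{merkurjev-norm}. If $\cd_2(F) \leq 2$, then the reduced norm of every quaternion algebra is surjective \cite{merkurjev-suslin}, which means $I^3 F = 0$. By Albert's theorems, every class of period $2$ and index dividing $4$ is the Clifford invariant of a $6$-dimensional form in $I^2 F$, and such a form is anisotropic if and only if its Clifford invariant has index $4$ \cite[\S 16]{kmrt}.

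\begin{thm} \label{main}
  Every field of characteristic $\neq 2$ is contained in a perfect field $k$ of cohomological dimension one such that:
  \begin{itemize}
   \item[i)] $u(k') = 2$ for every finite extension $k'/k$.
   \item[ii)] $u(F) \leq 6$ for every function field in one variable $F/k$.
   \item[iii)] $u(k(t)) = 6$.
   \item[iv)] $\ind(\alpha)$ divides $\per(\alpha)^2$ for every $F$ as in ii and every $\alpha \in \Br(F)$. There is a class of period $2$ and index $4$ over $k(t)$.
  \end{itemize}
  In particular, $u_s(k) = 3$.
\end{thm}
\begin{proof}
  Let $\Omega$ be an algebraic closure of the given field, and take $k$ as in proposition \ref{tower}. Its absolute Galois group is a pro-$2$-group with $\Coh^2(k, \integers/2) = 0$; hence it is a free pro-$2$-group \cite[I, \S 4]{serre}. It is nontrivial because $S(k) = \emptyset$. So $\cd(k) = 1$.

  i) There is no quaternion division algebra over $k'$, so $u(k') \leq 2$. On the other hand, $k'$ has a quadratic extension, since the Galois group of $k$ is an infinite pro-$2$-group.

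  ii) We have $\cd_2(F) \leq 2$ by \cite[II, \S 4.2]{serre}, and therefore $I^3 F = 0$. Hence every form $\tau \in I^2 F$ satisfies $c \tau \cong \tau$ for all $c \in F^*$. If $\dim \tau > 0$, it follows that $\tau$ represents all of $F^*$.

  Let $\theta$ be a nondegenerate form of dimension $7$ over $F$. Choose $c \in F^*$ such that $\theta \perp \langle c \rangle$ lies in $I^2 F$. By proposition \ref{tower}.iii, the Clifford invariant of this form has index dividing $4$, so it is also the Clifford invariant of a $6$-dimensional form $\tau \in I^2 F$. Using $I^3 F = 0$ again, we get
  \begin{displaymath}
    \theta \perp \langle c \rangle \cong \tau \perp \langle -c, c \rangle \qquad\text{and thus}\qquad \theta \cong \tau \perp \langle -c \rangle.
  \end{displaymath}
  As $\tau$ represents $c$, the form $\theta$ is isotropic.

  iii) The form $\varphi$ is anisotropic over $F = k(t)$, because $S(k) = \emptyset$. Choose $c \in F^*$ such that $\varphi \perp \langle c \rangle$ lies in $I^2 F$. If this form were isotropic, then we would have $\varphi \cong \tau \perp \langle -c \rangle$ for a $4$-dimensional form $\tau \in I^2 F$, and $\varphi$ would be isotropic as in ii. So $\varphi \perp \langle c \rangle$ is anisotropic of dimension $6$.

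  iv) The Clifford invariant of $\varphi \perp \langle c \rangle$ has period $2$ and index $4$.

  By Tsen's theorem, every $\alpha \in \Br(F)$ is split by a finite Galois extension of the field of constants. Hence $\per(\alpha) = 2^j$ for some $j$, and we use induction on $j$. If $j \geq 1$, then $2^{j-1} \alpha$ is a sum of quaternion classes; so it is split by an extension $F'/F$ of degree dividing $4$. This $F'$ is again a function field in one variable over $k$, and $\per(\alpha_{F'})$ divides $2^{j-1}$. Thus $\ind(\alpha)$ divides $4 \cdot 4^{j-1}$.
\end{proof}

The same tripling occurs in every finite positive cohomological dimension:

\begin{cor}
  Let $k$ be as in theorem \ref{main}, and put $K_n := k((s_1)) \ldots ((s_n))$. Then $u(K') = 2^{n+1}$ for every finite extension $K'/K_n$, whereas
  \begin{displaymath}
    u(K_n(t)) = 3 \cdot 2^{n+1} \qquad\text{and}\qquad u_s(K_n) = 3 \cdot 2^n.
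  \end{displaymath}
\end{cor}
\begin{proof}
  If $K$ is a complete discretely valued field with residue field $\kappa$ of characteristic $\neq 2$, then $u(K) = 2 u(\kappa)$ by Springer \cite[VI, \S 1]{lam}, and $u_s(K) = 2 u_s(\kappa)$ by \cite[Theorem 4.10]{hhk}. So only the lower bound for $u(K_n(t))$ remains to be checked. The Gauss valuation of $K_n(t)$ has uniformizer $s_n$ and residue field $K_{n-1}(t)$. If $\theta$ lifts an anisotropic diagonal form over the latter, then $\theta \perp s_n \theta$ is anisotropic. Now use induction on $n$, starting from theorem \ref{main}.iii.
\end{proof}

\begin{rem} \upshape
  The number $4$ in theorem \ref{reduction} cannot be lowered to $2$. Otherwise the proof of proposition \ref{tower} would give a field $k$ with $S(k) = \emptyset$ and $\cd(k) = 1$ such that all classes of period $2$ over $k(t)$ have index $2$, in contradiction to the proof of theorem \ref{main}.iv.
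\end{rem}

\begin{rem} \upshape
  No field has $u$-invariant $3$, $5$ or $7$ \cite[XI, Proposition 6.8]{lam}, and $2 u_s(k)$ is the supremum of the numbers $u(F)$ because $u(k'(t)) \geq 2 u(k')$. Together with algebraically closed and finite fields, theorem \ref{main} therefore shows that the strong $u$-invariants smaller than $4$ are exactly $1$, $2$ and $3$. We do not decide whether a finite strong $u$-invariant is always an integer, cf.\ \cite{bdm}, nor whether $u(k(t))$ is finite for \emph{every} field $k$ of cohomological dimension one.
\end{rem}

\end{document}
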